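\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\def\C{\mathbb C}\def\PP{\mathbb P}\def\N{\mathbb N}
\def\cO{\mathcal O}\def\cH{\mathcal H}
\def\ord{\operatorname{ord}}\def\Hom{\operatorname{Hom}}
\def\Nm{\operatorname{Nm}}\def\unit{\mathrm{unit}}
\newcommand{\neu}[1]{\par\medskip\refstepcounter{subsection}\label{#1}%
\noindent{\bf(\thesubsection)}\enspace\ignorespaces}
\newenvironment{claim}[1]{\par\medskip\noindent{\bf #1.}\enspace\slshape}{\par\medskip}
\newenvironment{proof}{\par\noindent{\sl Proof.}\enspace}{\hfill$\square$\par\medskip}
\newcommand{\head}[1]{\par\medskip\noindent{\sl #1.}\enspace}
\parskip=\smallskipamount

\title{\bf The deformation components of rational quintuple points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

The cotangent cohomology of a rational surface singularity can be
computed from its successive blow-ups, by the formulas of
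{\sc Christophersen} and {\sc Gustavsen} \cite{CG} and of {\sc Stevens}
\cite{S2}. These count the variables of the versal base space and bound
the number of its equations. They do not say what its irreducible
components are. In this paper we determine the components for all
rational singularities of multiplicity five.

Up to multiplicity three the base space is smooth. Multiplicity four
was settled by {\sc De Jong} and {\sc Van Straten} \cite{JS2}: the number
of components exceeds the number of infinitely near quadruple points
by one, and each has smooth normalisation. Beyond that the components
are known for special classes, such as quotient singularities
\cite{KS,Ch,S1}. {\sc Park} and {\sc Shin} \cite{PS2} have a procedure
which produces equations for the base space of any given normal surface
singularity. They also disprove the conjecture of {\sc Koll\'ar} \cite{K},
which would have described the components by partial resolutions.
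Nor can one always reduce to cones over rational normal curves by a good
maximal deformation: the examples at the end of \cite{S2} include a
quintuple point.

To a rational quintuple point $X$ we attach a plane curve $Z$, of degree
five over a disc with coordinate $x$, and a meromorphic section $P$ of
$\bigwedge^2\cO_Z$, defined up to a cube root of unity. The ideals of
finite colength
$$
H=\bigl\{\,I\subset\cO_Z \bigm| x^{n/3}P\in\textstyle\bigwedge^2 I,
\ \ n=\dim\cO_Z/I\,\bigr\}
$$
form a projective variety. Theorem \ref{main} says that {\sl the
irreducible components of the versal base space of $X$ correspond
bijectively to the connected components of $H$}. Their dimension is
$2n/3$ plus a constant. For an isolated point of $H$ the normalisation
of the component is, up to a smooth factor, a space of quasi-maps from
$\PP^1$ to the Grassmannian $G(2,5)$.

If the fundamental cycle is reduced, then $H$ is finite and everything can
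be read off from the resolution graph. The graph defines a metric $d$ on
five points, and the components correspond to the ways of writing it as a
sum of cut metrics (Theorem \ref{cuts}):
$$
d=\sum_i f_i\,\delta_{\{i\}}+\sum_{i<j}e_{ij}\,\delta_{\{i,j\}}\;,
\qquad f_i,\,e_{ij}\in\N\;.
$$
In the language of \cite{JS4}, every combinatorial incidence matrix is
realised, and by exactly one component. Realisability and uniqueness are
the two problems about these matrices raised there; see also
\cite{NP,PS1}. The result does not extend to multiplicity six, where
the graph does not even determine the Milnor numbers of the smoothings.

We start from two tools of \cite{JS1,JS2}: projection to $\C^3$, and the
freedom to change the equation of the image by the square of the
conductor. In multiplicity five this freedom suffices to replace $X$ by
a family of rational plane quintics. A rational quintic meets the line
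at infinity in five points, and the cone over $G(2,5)$ enters because it
contains the universal torsor of $\overline M_{0,5}$ \cite{Sk}. We
construct a version of this torsor which allows the five points to
come together.

We describe only the reduced base space. When the fundamental cycle is
not reduced, $H$ is obtained from equations of $X$, and we do not decide
whether it is always finite or depends only on the graph.

\section{Plane quintics}

\neu{prel}
Let $X$ be a rational surface singularity and $S$ the base of its
miniversal deformation. We use versality in the strong form
\cite[II.1]{GLS}: a map to $S$ which induces a given deformation over a
closed subgerm $T_0\subset T$ extends to a map inducing it over $T$.
Nearby singularities are rational and hence smoothable \cite{A}. By
openness of versality the general fibre over each component of $S$ is
smooth, and $S$ is smooth at the points with smooth fibre. A Milnor fibre
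has $b_1=0$. A component with Milnor number $\mu$ has dimension
$$
h^1(\widetilde X,\Theta_{\widetilde X})-2(r-\mu)\;,
$$
where $r$ is the number of exceptional curves on the minimal resolution
$\widetilde X$ \cite{W}.

\neu{rc}
Let $J$ be a Cohen--Macaulay ideal of codimension two in a smooth space,
with Hilbert--Burch matrix $M$. Write $F\in J$ as $F=\det(M|\alpha)$ with
a column $\alpha$. The pair $(J,F)$ satisfies the {\sl ring condition\/}
if all submaximal minors of $(M|\alpha)$ lie in $J$. The same definition
applies to flat families.

\begin{claim}{Theorem {\rm\cite[\S1]{JS1}}}
A Cohen--Macaulay space with a finite map onto the hypersurface $F=0$,
which is generically an isomorphism, is equivalent to a pair $(J,F)$
satisfying the ring condition. Here $J$ is the conductor, and the
structure sheaf of the source is $\Hom(J/F,\cO/F)$. Deformations of the
map correspond to flat deformations of $J$ and of the hypersurface which
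preserve the ring condition.
\end{claim}

The condition consists of ideal memberships, so the statement passes from
Artinian base spaces to arbitrary germs. For fixed $J$ the admitted
functions $F$ form an ideal. It contains $J^2$, as one sees by taking the
entries of $\alpha$ in $J$. It equals $J^2$ if $J$ is a complete
intersection, and it is $(y,z)^3$ for $J=(y,z)^2\subset\C\{y,z\}$.

\neu{B}
Consider the subschemes $\Sigma\subset\C^2$ of length six which do not lie
on a conic. They form an affine open subset of the Hilbert scheme. The
ideal $J$ of $\Sigma$ is generated by four cubics with leading forms
$y^3$, $y^2z$, $yz^2$, $z^3$. Therefore, also in families,
\begin{equation}\label{div}
\text{every polynomial is congruent modulo $J^2$ to one of degree at
most five.}
\end{equation}
Let $B$ be the affine scheme of pairs $(J,q)$ satisfying the ring
condition, where $q\in\C[y,z]$ has degree five and contains $z^5$ with
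coefficient one. Write the leading form of $q$ as $y^5g(z/y)$, and let
$Z$ be the scheme $g(\zeta)=0$. It is the intersection of the quintic
with the line at infinity.

By Theorem \ref{rc} a point of $B$ gives a finite map $C\to\PP^2$, which
is an isomorphism onto the quintic outside $\Sigma$. The homogenised
matrix $(M|\alpha)$ gives a resolution
$$
0\to\cO(-2)^4\to\cO\oplus\cO(-1)^3\to\cO_C\to0\;,
$$
so $C$ is connected of arithmetic genus zero. Conversely, take a finite
map of degree five from a nodal curve $C$ of genus zero, which is an
embedding near infinity and misses the point at infinity of the $z$-axis.
Its conductor has colength six, and $H^0(J(2))=H^0(\omega_C)=0$. So we get
a point of $B$, and likewise for families.

Let $B^*\subset B$ be the open set where $C$ is smooth. Let $D_1$ and
$D_2$ be the sets where $Z$ is reduced and $C$ consists of two smooth
curves meeting in a node, of degrees $(1,4)$ and $(2,3)$ respectively.
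Then
$$
B^\circ=B^*\cup D_1\cup D_2
$$
is open in $B$ and in the space of stable maps. It is smooth of dimension
14, and $D_1$, $D_2$ are smooth divisors, given by the smoothing parameter
of the node.

\neu{codim}
Let $B'\subset B$ be the open set where $\Sigma$ is a local complete
intersection, except possibly at one point, at which $J$ is the square of
the maximal ideal and $q$ has an ordinary triple point.

\begin{claim}{Lemma}
$B'$ is smooth of dimension $14$, and $B'\setminus B^\circ$ has dimension
at most $12$.
\end{claim}

\begin{proof}
Near each point of $\Sigma$ the deformations of $(J,q)$ are unobstructed.
For a complete intersection the condition is $q\in J^2$, and at the triple
point one deforms three smooth branches. By (\ref{div}), local liftings
over a small extension agree modulo $J^2$ with a polynomial lifting of
degree five. So $B'$ is smooth. If $\Sigma$ is a local complete
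intersection, the admitted polynomials form a vector space of dimension
$21-18=3$, which gives $12+2$ parameters. The locus with a triple point is
irreducible of dimension $8+(21-6-9)-1=13$. It is a divisor, because the
triple point deforms into three nodes.

Suppose that $q$ is reduced, with $k$ components. Then $C$ is obtained
from $k$ smooth rational curves by gluing transversally, in one of finitely
many ways. Such $q$ depend on $15-k$ parameters. For $k=2$ the general one
is transversal to the line at infinity. So these points contribute at most
12 to the dimension of $B'\setminus B^\circ$.

It remains to show that the non-reduced $q$ fill no divisor. Let $\Sigma$
consist of six distinct points, no three collinear; $q$ is singular at
all of them. If $q$ contained a double line, the residual cubic would be
singular at four points, no three collinear. If $q$ contained a double
conic, the residual line would be singular. So $q$ is reduced. The rest of
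$B'$ lies in three irreducible divisors: $\Sigma$ has three collinear
points, or it is a non-reduced local complete intersection, or there is a
triple point. Each contains a reduced $q$. Take respectively five general
lines, glued at the points on one of them; a conic tangent to a nodal
cubic, glued at a transversal intersection; and five lines of which three
are concurrent, glued at the points on one of the other two.
\end{proof}

\neu{model}
From here until the end of Section 3 the multiplicity of $X$ is five. Put
$R=\C\{x\}$.

\head{Definition}
A {\sl model\/} of $X$ consists of a finite, generically injective map
$(x,y,z)$ from $X$ to $\C^3$, an equation $F$ of the image, and a
polynomial $q\in R[y,z]$ of degree five, monic in $z$, with the following
properties. The conductor $J$ restricts to $(y,z)^3$ on $x=0$, and
$F-q\in J^2$. Thus $(J,q)$ is an arc
$$
\gamma\colon(\C,0)\to B\;.
$$
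For $x\neq0$ the point $\gamma(x)$ lies in $B^*$ and has reduced $Z$.

\begin{claim}{Lemma}
Every rational quintuple point has a model.
\end{claim}

\begin{proof}
Choose $x$, $y$, $z$ general. The section $x=0$ is a partition curve
\cite{BC}: its local ring is $\C+y\widetilde\cO$, with $\widetilde\cO$ the
normalisation. The function $\zeta=z/y$ generates $\widetilde\cO$ over
$\C\{y\}$. The local ring has basis $1,y\zeta,\dots,y\zeta^4$, and that of
the plane image has basis $1,y\zeta,\dots,y^4\zeta^4$. So the conductor has
colength $1+2+3=6$. It contains $(y,z)^3$, and is therefore equal to it.
Furthermore $F(0,y,z)$ has order five and contains $z^5$. By Nakayama's
lemma there is a $q\equiv F \bmod J^2$ of degree five in $y$, $z$. We make
it monic by multiplying $F$ and $q$ with a unit.

The double curve of a general projection is reduced, so $\Sigma$ consists
of six distinct points for $x\neq0$. Quadrics take arbitrary values on
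them. After adding to $y$ and $z$ general quadratic polynomials in $y$, $z$,
multiplied by $x$, no three of the points are collinear. Their blow-up is
then a smooth cubic surface. On it the quintics in $J^2$ form the net
which defines the other contraction of the double six. The general member
is a rational curve with six nodes, transversal to the line at infinity.
So it suffices to add to $q$ a general element of $xJ^2$ of degree five,
and to rescale.
\end{proof}

\neu{lift}
Fix a model. A {\sl deformation $\xi$ of the model\/} over a germ $T$
consists of a map $h\colon T\to S$, extensions of $x$, $y$, $z$ to the
induced family, an extension of $F$ defining the image, and an extension
of $q$, monic of degree five, with $F-q\in J^2$. Here $J$ is the relative
conductor. It yields a deformation $\Gamma\colon(T\times\C,0)\to B$ of
$\gamma$. The next result is the form in which we use the
$J^2$-equivalence of \cite{JS2}.

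\begin{claim}{Proposition}
Let $\xi_0$ be a deformation of the model over a closed subgerm
$T_0\subset T$, with associated maps $h_0$ and $\Gamma_0$.

{\rm a)} Every extension of $h_0$ to $T$ comes from an extension of $\xi_0$.

{\rm b)} Every extension of $\Gamma_0$ to $T$ comes from an extension of
$\xi_0$.
\end{claim}

\begin{proof}
a) Extend $x$, $y$, $z$, then the equation $F$, then $q$ arbitrarily. If
$\mathfrak a$ is the ideal of $T_0$, the class of $F-q$ lies in
$\mathfrak a\,(\cO/J^2)$. The module $\cO/J^2$ is generated over
$\cO_T\{x\}$ by the monomials of degree at most five. So we can correct $q$
by a polynomial vanishing over $T_0$, and then rescale $F$ and $q$.

b) Now $J$ and $q$ are given over $T$. Extend $F_0-q_0$ to an element of
$J^2$, and let $F$ be its sum with $q$. The ring condition holds for
$(J,F)$. Theorem \ref{rc} gives a deformation of $X$ with functions $x$,
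$y$, $z$, and versality gives $h$.
\end{proof}

\section{The Grassmannian}

\neu{smooth}
Let $g$ be monic of degree five, with roots $a_1,\dots,a_5$, and put
$\cO_Z=\C[\zeta]/g$. For a decomposable element
$P=u_0\wedge u_1\in\bigwedge^2\cO_Z$ set
$$
P_{ij}=u_0(a_i)u_1(a_j)-u_0(a_j)u_1(a_i)\;,\qquad
\Pi(P)=\prod_{i<j}\frac{P_{ij}}{a_i-a_j}\;.
$$
Then $\Pi$ is a polynomial in $g$ and $P$, which is non-zero exactly when
$(u_0:u_1)$ embeds $Z$ in $\PP^1$. Assume this. By symmetry in the other
roots, the formula $\eta(a_i)=\prod_{j\neq i}P_{ij}/(a_i-a_j)$ defines a
unit $\eta\in\cO_Z$, also if $g$ has multiple roots. Choose binary
quintics with
$$
Q_0=\prod_j\bigl(u_1(a_j)w_0-u_0(a_j)w_1\bigr)\;,\quad
Q_1(u_0,u_1)=\eta^2\;,\quad Q_2(u_0,u_1)=\zeta\eta^2\;.
$$
The functions $y=Q_1/Q_0$ and $z=Q_2/Q_0$ are determined up to additive
constants. They define a map $\PP^1\to\PP^2$, under which the inverse image
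of the line at infinity is $Z$, embedded by $\zeta$. We fix the constants
by prescribing the centre of gravity $\tau\in\C^2$ of $\Sigma$, and obtain
a point $b(g,P,\tau)\in B^*$.

Two rules follow directly from the formulas.
\begin{itemize}
\item A linear substitution of $u_0$, $u_1$ with determinant $c$ multiplies
$y$ and $z$ by $c^3$. In particular $b$ depends only on $P$.
\item Multiplying $u_0$ and $u_1$ by a unit $e\in\cO_Z$ multiplies the
polar parts of $y$ and $z$ by $e\Nm(e)$.
\end{itemize}

\begin{claim}{Lemma}
The map $b\colon\{\Pi\neq0\}\to B^*$ is an unramified covering of degree
three. Its covering transformations multiply $P$ by cube roots of unity.
\end{claim}

\begin{proof}
Locally on $B^*$ identify $C$ with $\PP^1$, and write the embedding of $Z$
as $(u_0:u_1)$. The given function $y$ and the one constructed above both
generate $\cO_C(Z)/\cO_C$, so their polar parts differ by a unit $e$. Then
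$P=\Nm(e)^{-1/3}\,eu_0\wedge eu_1$ gives the required point. If $P$ and
$c\,eu_0\wedge eu_1$ give the same point, where now $P=u_0\wedge u_1$, then
$c^3e\Nm(e)=1$. So $e$ is a scalar and $(ce^2)^3=1$.
\end{proof}

If $Z$ is reduced, write $y=\sum v_i/(w-w_i)+\mathrm{const}$ in a
coordinate $w$ on $C$. Then $z=\sum a_iv_i/(w-w_i)+\mathrm{const}$. The
quantity
\begin{equation}\label{phi}
\varphi_{i;jk}=\frac{v_i\,(w_j-w_k)}{(w_i-w_j)(w_i-w_k)}
\end{equation}
does not depend on the coordinate, being the difference of the values of
$v_i/(w-w_i)$ at $w_k$ and $w_j$. For $P=1\wedge w$ we find
$v_i=-g'(a_i)^{-2}\prod_{j\neq i}(w_i-w_j)$. Together with the two rules
this gives, for $\{i,j,k,l,l'\}=\{1,\dots,5\}$,
\begin{equation}\label{cubic}
\varphi_{i;jk}=\pm\, g'(a_i)^{-2}\,P_{jk}P_{il}P_{il'}\;.
\end{equation}

\neu{W}
Let $G\subset\bigwedge^2\C^5$ be the affine cone over $G(2,5)$, and
consider the normal variety
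$$
W=\operatorname{End}(\C^5)\times(\C^5)^*\times G\times\C^2
$$
with points $(A,\lambda,p,\tau)$. Let $g$ be the characteristic polynomial
of $A$. There is a unique linear map $\iota\colon\C^5\to\cO_Z$ with
$\iota A=\zeta\iota$ whose coefficient of $\zeta^4$ is $\lambda$, and it
depends polynomially on $(A,\lambda)$. Put
$$
N=\det\iota\;,\qquad P=N^{-1/3}\,(\textstyle\bigwedge^2\iota)(p)\;,\qquad
\widetilde\Pi=N^{-4}\,\Pi\bigl((\bigwedge^2\iota)(p)\bigr)
=N^{-2/3}\,\Pi(P)\;.
$$
Where $A$ has distinct eigenvalues we use coordinates $\lambda_i$, $p_{ij}$
in an eigenbasis. Then $\iota$ is diagonal with respect to the idempotents
of $\cO_Z$, with entries $g'(a_i)\lambda_i$. Hence
\begin{equation}\label{eigen}
N=\unit\cdot\prod\lambda_i\;,\quad
P_{ij}=\unit\cdot N^{-1/3}\lambda_i\lambda_jp_{ij}\;,\quad
\widetilde\Pi=\unit\cdot\prod p_{ij}\;.
\end{equation}
The discriminant of $A$ defines an irreducible divisor, on which $N$ does
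not vanish identically. So $\widetilde\Pi$ is regular in codimension one,
and therefore on $W$.

Let $W^*$ be the set $N\widetilde\Pi\neq0$. Let $W^\circ$ be its union with
the set where the eigenvalues are distinct and just one of the fifteen
coordinates $\lambda_i$, $p_{ij}$ vanishes. As the discriminant meets
$W^*$, the complement of $W^\circ$ has codimension at least two.

\begin{claim}{Proposition}
The map $b(g,P,\tau)$ on $W^*$ extends to a morphism $\beta\colon W\to B$.
It maps $W^\circ$ onto $B^\circ$, with local holomorphic sections. On
$W^\circ$ the divisors $\beta^*D_1$ and $\beta^*D_2$ are those of $N$ and
$\widetilde\Pi$.
\end{claim}

\begin{proof}
Near a point of $W^\circ\setminus W^*$ write $p=u_0\wedge u_1$, with all
entries of $u_0$ non-zero, and let $w_i$ be the entries of $u_1/u_0$. By the
rules of (\ref{smooth}),
\begin{equation}\label{res}
w_i-w_j=\unit\cdot p_{ij}\;,\qquad
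v_i=\unit\cdot\lambda_i\prod_{j\neq i}(w_i-w_j)\;,
\end{equation}
with units independent of $\lambda$. Let $t$ be the vanishing coordinate,
say $\lambda_1$ or $p_{12}$, and put $\Xi=\{1\}$ or $\{1,2\}$ accordingly.
Then $v_i$ is $t$ times a unit for $i\in\Xi$, and a unit otherwise. Blow up
$t=w-w_1=0$. The poles indexed by $\Xi$ become distinct simple poles on the
new component, which has coordinate $(w-w_1)/t$. The other poles stay on
the old component. We get a family in $B^\circ$, in which the node has
smoothing parameter $t$. So $\beta$ is defined on $W^\circ$. It extends to
$W$, because $W$ is normal and $B$ is affine.

Over $B^*$ we get sections from Lemma \ref{smooth}, with $\iota$ the
identity. Near $D_1$ or $D_2$ contract the component of smaller degree. The
$w_i$ and $v_i$ then have the form just described. Take $A$ diagonal and
$p=1\wedge w$, and solve (\ref{res}) for $\lambda$.
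\end{proof}

\neu{adm}
Let $\Delta$ be a closed disc $|x|\leq\epsilon$, and $\Gamma\colon\Delta\to B$
a holomorphic map sending the boundary to $B^*$. We call $\Gamma$
{\sl general\/} if it lies in $B^\circ$ and is transversal to $D_1$ and
$D_2$. For any $\Gamma$ the polynomial $g$ defines a plane curve
$Z\subset\Delta\times\C$, and $\cO_Z$ is free of rank five over $\Delta$.
Lemma \ref{smooth} gives a section $P$ of $\bigwedge^2\cO_Z$ on
$\Gamma^{-1}(B^*)$, up to a cube root of unity.

\head{Definition}
Let $I\subset\cO_Z$ be an ideal of finite colength $n$, and $N(x)$ the
characteristic polynomial of $x$ on $\cO_Z/I$. We call $I$ {\sl admissible\/}
if a branch of $N^{1/3}P$ is a single-valued holomorphic section of
$\bigwedge^2I$.

Choose a basis of an admissible $I$. Let $A$ be multiplication by $\zeta$
and $\iota$ the inclusion. Then $\det\iota$ equals $N$ up to a unit, and we
obtain a map $\sigma\colon\Delta\to W$ with $\beta\sigma=\Gamma$. Conversely,
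if $\sigma$ sends the boundary to $W^*$, the image of $\iota$ is admissible
for $\beta\sigma$.

\begin{claim}{Lemma}
The colength of an admissible ideal over a point of $\Delta$ is at most
$\frac32\ord\Pi(P)$; in particular it is zero over $\Gamma^{-1}(B^*)$. A
general $\Gamma$ has exactly one admissible ideal. Its colength is the number
of intersection points with $D_1$.
\end{claim}

\begin{proof}
The bound says that $\widetilde\Pi\circ\sigma$ is holomorphic. For general
$\Gamma$, local sections of $\beta$ give an admissible ideal, and
(\ref{eigen}) gives the orders of $P$. At a point of $D_2$ the section $P$ is
single-valued and $\ord\Pi(P)=1$. So the local colength is divisible by three
and at most one. At a point of $D_1$, with $\Xi=\{1\}$, the $P_{1j}$ have
order $2/3$, the other $P_{jk}$ have order $-1/3$, and $\ord\Pi(P)=2/3$. So
the local colength is one. As $x^{1/3}P_{jk}$ is a unit for $j,k\neq1$, the
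ideal must be that of the first point.
\end{proof}

Now let $\Gamma_t$, $t\in T$, be a deformation of $\gamma$ over a reduced
germ. Choose $\Delta$ and then $T$ so small that $\Gamma_t(x)\in B^*$ for
$\epsilon/2\leq|x|\leq\epsilon$. Generality is a Zariski open condition on
$t$. For fixed $n$, the admissible pairs $(t,I)$ form an analytic subset $\cH$
of the relative Hilbert scheme. Indeed, single-valuedness of $N^{1/3}P$ on the
boundary circle is a congruence for $n$. The remaining condition is that its
negative Laurent coefficients vanish, in a basis of $I$. The same argument
shows that $\sigma$ can locally be chosen to depend holomorphically on the
point of $\cH$. By the Lemma, $\cH$ is proper over $T$.

We denote by $H$ the set of all admissible ideals of $\gamma$. They are
supported over $x=0$, so $N=x^n$, and $n$ is bounded. Thus $H$ is the
projective variety of the introduction. For $I\in H$ let $m(I)$ be the largest
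integer $m$ with $x^{n/3}P\in x^m\bigwedge^2I$.

\neu{Y}
Let $Y_m$ be the reduced variety of pairs $(Q,\rho)$, where $Q(x)$ is monic of
degree $m$ and $\rho$ is a $2\times3$ matrix of polynomials of degree less than
$m$, whose maximal minors are divisible by $Q$. We take its germ at $(x^m,0)$.
So $Y_0$ is a point, and $Y_1$ is the product of a line and the cone over
$\PP^1\times\PP^2$.

Equivalently, $Y_m$ consists of the decomposable polynomial vectors with
leading term $x^me_1\wedge e_2$. Hence $Y_m\times\C^6$ is a chart of the space
of quasi-maps of degree $m$ to $G(2,5)$. This space is the image of an
irreducible Quot scheme \cite{St}, so it is the quantum Grassmannian of
{\sc Sottile} and {\sc Sturmfels} \cite{SS}. By their theorem $Y_m$ is normal
and Cohen--Macaulay of dimension $5m$. In particular the germ is irreducible.

Let $\sigma$ be the arc in $W$ belonging to $I\in H$, and $m=m(I)$. Choose the
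basis of $I$ such that $p=x^me_1\wedge e_2$. We analyse its deformations by
Weierstrass division, as in \cite{D}.

\begin{claim}{Lemma}
A deformation of $\sigma$ over a reduced germ $T_0$ determines functorially a
map $T_0\to Y_m$. The deformation extends to a germ
$T=Y_m\times\C^k\supset T_0$, in such a way that the map to $Y_m$ is the
projection and $\beta\sigma_t$ is general for general $t\in T$.
\end{claim}

\begin{proof}
After dividing $p$ by a unit, $p_{12}$ is a Weierstrass polynomial $Q$. Let
$\rho$ be the matrix of remainders of $p_{1j}$, $p_{2j}$, $j=3,4,5$, on division
by $Q$. As $Q$ is not a zero-divisor, the Pl\"ucker relations reduce to
$Qp_{jk}=p_{1j}p_{2k}-p_{1k}p_{2j}$. They can be solved for the $p_{jk}$, and
uniquely so, exactly when $(Q,\rho)\in Y_m$. A deformation is therefore a map
to $Y_m$ together with finitely many unconstrained power series: the unit, the
six quotients, $A$, $\lambda$ and $\tau$. Embed $T_0$ in $Y_m\times\C^k$ over
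$Y_m$ and extend these series.

For a general point of $Y_m$ the vector $p(x)$ has no zeros. The set $p\neq0$
in $W$ is homogeneous, under translations in $A$, $\lambda$, $\tau$ and the
action of $GL_5$ on $p$. So a general small translate of such an arc lies in
$W^\circ$ and is transversal to the divisors of $N$ and $\widetilde\Pi$. Its
image under $\beta$ is general. Hence some one-parameter deformation of
$\sigma$ has general images. Attach its base to $T_0$ at the origin before
embedding. As $T$ is irreducible, the last assertion follows.
\end{proof}

\section{The components}

\neu{exist}
We call a one-parameter deformation $\xi$ of the model {\sl general\/} if
$\Gamma_t$ is general for $t\neq0$. By (\ref{adm}) the admissible ideals of the
$\Gamma_t$ then extend to a flat family over the disc, with a limit
$I(\xi)\in H$. We say that $\xi$ lies on a component $S'$ of $S$ if $h$ maps
to $S'$.

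\begin{claim}{Lemma}
On every component $S'$ lies a general $\xi$ which is a smoothing of $X$.
Every $I\in H$ is the limit of a general $\xi$.
\end{claim}

\begin{proof}
Take a smoothing on $S'$ and extend $x$, $y$, $z$. Add to them polynomials in
the ambient coordinates, with the coefficients as new parameters. As in
Proposition \ref{lift}\,a) we get a deformation of the model over a smooth germ
$T$. For general $t\in T$ the image of the smooth fibre has only ordinary
singularities. Its double curve is smooth apart from the triple points. These
lie in distinct planes $x=\mathrm{const}$, transversal to the three branches.
As $q\equiv F\bmod J^2$, the disc $\Gamma_t$ lies in $B'$.

Choose vector fields $\theta_j$ on the affine scheme $B$ which span the tangent
space at every smooth point. Compose $\Gamma$ with $\exp(\sum s_j\theta_j)$. By
Sard's theorem and Lemma \ref{codim}, the general member of the new family is
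general. Lift the family by Proposition \ref{lift}\,b). Its base is irreducible
and contains the given smoothing, which lies on no other component. So it maps
to $S'$, and a general curve in it gives $\xi$.

The second statement follows from Lemma \ref{Y} and Proposition
\ref{lift}\,b), with $T_0$ a point.
\end{proof}

\neu{conn}
\begin{claim}{Lemma}
If general deformations $\xi_1$, $\xi_2$ lie on the same component $S'$, then
$I(\xi_1)$ and $I(\xi_2)$ lie in the same connected component of $H$.
\end{claim}

\begin{proof}
A ramified base change does not affect the limits. So we may assume that $h_1$,
$h_2$ lift to the normalisation $\widetilde S$ of $S'$. Embed the two discs in
$T=\widetilde S\times\C^2$ as $(h_1(t),t,0)$ and $(h_2(t),0,t)$. The $\xi_i$
glue over their union, and extend to $T$ by Proposition \ref{lift}\,a). The
general members form a dense Zariski open subset of $T$. Over it $n$ is
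constant and $\cH\to T$ is bijective. Let $\cH'$ be the closure of this part of
$\cH$. The map $\cH'\to T$ is proper and bimeromorphic, and $T$ is normal. By
Zariski's main theorem its fibre over the origin is a connected subset of $H$.
This fibre contains both limits.
\end{proof}

\neu{dim}
\begin{claim}{Proposition}
There is a constant $c$, depending only on the model, with the following
property. If $\xi$ is general and $I(\xi)$ has colength $n$, the Zariski tangent
space of $S$ at $h(t)$ has dimension $c+2n/3$ for small $t\neq0$.
\end{claim}

\begin{proof}
The dimension in question is the rank of $E_S=\Hom(h^*\Omega_S,\C\{t\})$, and
$E_S/tE_S$ injects into $T^1_X$. Put
$$
E_B=\Hom(\Gamma^*\Omega_B,\C\{x,t\})\;,\qquad E_0=\Hom(\gamma^*\Omega_B,R)\;.
$$
We claim that $E_S\to T^1_X$ and $E_B\to E_0$ have isomorphic cokernels. The
vector space of first order deformations of the model maps onto $T^1_X$ and
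onto $E_0$. An element of it defines, together with $\xi$, a deformation over
the subgerm $t\varepsilon=0$ of the germ with ring
$\C\{t\}[\varepsilon]/\varepsilon^2$. By Proposition \ref{lift} this extends to
the whole germ if and only if the image in $T^1_X$ comes from $E_S$, and also if
and only if the image in $E_0$ comes from $E_B$. This proves the claim.

The module $E_B$ is reflexive over a regular ring of dimension two, so it is
free, of rank 14. The cokernel therefore has as length the order of the
determinant of $E_B/tE_B\to E_0$. To compute it we use a volume form on $B^*$.
The cone $G$ is Gorenstein. Its canonical generator $\omega_G$ transforms under
$GL_5$ by $\det^2$, and so has weight five for the scaling of $P$. The form
$$
\omega=dg\wedge d\tau\wedge\omega_G(P)\;,
$$
where $dg$ and $d\tau$ are the standard volume forms, is defined on $B^*$ up to
a cube root of unity, and has no zeros.

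Near a point of $D_2$ the map $(g,P,\tau)$ is holomorphic, with left inverse
given by $\beta$. So it is a local isomorphism, and $\omega$ has order zero
along $D_2$. Near a point of $D_1$ put $s=P_{23}^{-3}$. This is a local equation
of $D_1$, and
$$
P=s^{-1/3}\operatorname{diag}(s,1,1,1,1)\,p'
$$
with $p'$ holomorphic and $p'_{23}=1$. For the same reason $(g,s,p',\tau)$ is a
local isomorphism. The displayed one-parameter group acts on $\omega_G$ with
weight $-5/3+2=1/3$. So $\omega$ is $s^{1/3}ds/s$ times a volume form in the
other variables, and it has order $-2/3$ along $D_1$.

Let $\Phi(x,t)$ be the value of $\omega$ on a basis of $E_B$. For $t\neq0$ this
basis spans the tangent space at every point of $\Gamma_t$, and $\Gamma_t$ meets
$D_1$ in $n$ points. So $\Phi^3$ has winding number $-2n$ on the boundary of
$\Delta$. This persists for $t=0$, whence $\ord\Phi(x,0)=-2n/3$. If $\Phi_0$ is
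the value of $\omega$ on a basis of $E_0$, the cokernel has length
$-2n/3-\ord\Phi_0$. We can take $c=\dim T^1_X+\ord\Phi_0$.
\end{proof}

\begin{claim}{Corollary}
A general $\xi$ lies on exactly one component, whose dimension is $c+2n/3$.
\end{claim}

\begin{proof}
Let $\xi$ lie on $S'$. By Lemma \ref{conn} it has the same $n$ as a general
smoothing on $S'$. Along that smoothing $S$ is smooth, so $\dim S'=c+2n/3$. Then
the tangent space at $h(t)$ has dimension $\dim S'$, and $S$ is smooth there too.
\end{proof}

\neu{main}
\begin{claim}{Theorem}
Let $X$ be a rational surface singularity of multiplicity five, and $H$ the
variety of admissible ideals of a model of $X$.

{\rm1)} Taking limits defines a bijection from the irreducible components of the
versal base space of $X$ to the connected components of $H$.

{\rm2)} The component belonging to ideals of colength $n$ has dimension $c+2n/3$.

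{\rm3)} For an isolated point $I$ of $H$, the normalisation of the corresponding
component is isomorphic to $Y_{m(I)}$, up to smooth factors. If $Z$ is smooth,
this applies to all components.
\end{claim}

\begin{proof}
The map in 1) is well defined and surjective by Lemmas \ref{exist} and
\ref{conn}, and 2) is Corollary \ref{dim}. We prove injectivity in two steps.

First let $\xi_1$, $\xi_2$ be general, with the same limit $I$. Their families of
ideals give two deformations of one arc $\sigma$ in $W$. Let $T_0$ be the
transversal union of the two discs. By Lemma \ref{Y} the deformation of $\sigma$
extends to an irreducible germ $T\supset T_0$. Apply $\beta$, and extend $\xi_1$,
$\xi_2$ to $T$ by Proposition \ref{lift}\,b). The image of $T$ lies in one
component of $S$. By Corollary \ref{dim} this is the only component on which
either $\xi_i$ lies. So it depends only on $I$; we call it $S(I)$.

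Next let $s\mapsto I_s$ be a map from a smooth curve germ $T_0$ to $H$. It gives a
deformation $\sigma_s$ with $\beta\sigma_s=\gamma$ for all $s$. Extend it to $T$ as
in Lemma \ref{Y}, and extend the {\sl constant\/} deformation of the model over
$T_0$ accordingly. A representative of $T$ maps to one component $S'$. For small
$s\in T_0$ the germ of this family at $s$ is again a deformation of our model. It
contains general one-parameter deformations, and their limit is $I_s$. So
$S(I_s)=S'$. Thus $S(I)$ is constant along irreducible curves in $H$. As $H$ is
projective, it is constant on connected components. This proves 1).

For 3) write $\operatorname{ec}V=\operatorname{embdim}V-\dim V$. If a map of germs
$V\to V'$ has a section, it is surjective on Zariski tangent spaces. Then $V$ embeds
in $V'\times\C^j$, with $j$ the difference of the embedding dimensions. So
$\operatorname{ec}V\geq\operatorname{ec}V'$. If equality holds and $V'$ is reduced
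and irreducible, then $V\cong V'\times\C^j$.

Let $\widetilde S$ be the normalisation of $S(I)$, and $m=m(I)$. Consider the family
over $T_1=\widetilde S\times\C^2$ from the proof of Lemma \ref{conn}. The fibre of
$\cH'\to T_1$ over the origin is the point $I$, so this map is an isomorphism. We
obtain a deformation of $\sigma$ over $T_1$. Extend it, together with the deformation
of the model, to $T_2=Y_m\times\C^k\supset T_1$. As $T_2$ is normal, the map
$T_2\to S(I)$ lifts to $\widetilde S$. On $T_1$ the lift is the projection, so it has
a section. Hence $\operatorname{ec}Y_m\geq\operatorname{ec}\widetilde S$.

Now embed $T_2$ in $T_3=\widetilde S\times\C^l$ over $\widetilde S$, and extend the
deformation of the model by Proposition \ref{lift}\,a). As for $T_1$ we get a flat
family of admissible ideals. Over $T_2$ it is the given family, by uniqueness for
general members. Extending the basis gives a deformation of $\sigma$, and so a map
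$T_3\to Y_m$. On $T_2$ it is the projection, so it too has a section. Therefore
$\operatorname{ec}\widetilde S=\operatorname{ec}Y_m$ and
$\widetilde S\times\C^l\cong Y_m\times\C^j$.

Finally, a smooth $Z$ has only finitely many ideals of bounded colength supported
over $x=0$.
\end{proof}

\section{Reduced fundamental cycle}

\neu{tree}
Let $X$ have reduced fundamental cycle and any multiplicity $e$. To a vertex of the
resolution graph with self-intersection $-b$ and valency $v$ attach $b-v$ new ends.
The resulting tree has $e$ such ends. Let $d_{ij}$ be the number of edges between the
ends $i$ and $j$.

A general function $x$ exhibits $X$ as a deformation of the $e$ coordinate axes in
$\C^e$. Every deformation of this curve has equations of the form
\begin{equation}\label{axes}
(z_i-\alpha_{ij})(z_j-\alpha_{ji})=c_{ij}\;,
\end{equation}
with coefficients in the base ring; see \cite{JS3}. Homogenising gives a family of
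curves of genus zero with $e$ disjoint sections at infinity. On a smooth fibre
$z_i=v_i/(w-w_i)+\mathrm{const}$, and $\alpha_{ij}$ is its value at $w_j$. So
(\ref{phi}) defines holomorphic functions $\varphi_{i;jk}=\alpha_{ik}-\alpha_{ij}$.
For $X$ itself
\begin{equation}\label{order}
\ord\varphi_{i;jk}=\tfrac12(d_{ij}+d_{ik}-d_{jk})\;.
\end{equation}
Indeed, on the resolution the fibre $x=0$ is reduced, and its dual graph is our tree.
Blow down all its components except the one where the paths between $i$, $j$, $k$
meet. Then $w_i$, $w_j$, $w_k$ are distinct at $x=0$. If the end $i$ has distance
$\ell$ from this component, then $(w-w_i)/x^\ell$ is a coordinate on it. So $v_i$ has
order $\ell$, which is the right hand side of (\ref{order}).

For a proper non-empty subset $\Xi$ of the ends, the {\sl cut metric\/} $\delta_\Xi$
has value one on the pairs separated by $\Xi$, and zero on the others. Given a
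smoothing, extend $x$ to a function which has non-degenerate critical points with
distinct values on the general fibre. Each singular curve has two components and so
defines a cut. There $\varphi_{i;jk}$ has a simple zero if the cut separates $i$ from
both $j$ and $k$, and it has no other zeros. By (\ref{order}), $d$ is the sum of these
cuts. If their number is $\nu$, the Euler characteristic of the Milnor fibre is
$2-e+\nu$, so $\mu=\nu-e+1$. Singling out one end turns the list of cuts into the
incidence matrix of \cite{JS4}.

\neu{cuts}
\begin{claim}{Theorem}
Let $X$ be a rational quintuple point with reduced fundamental cycle. The components
of its versal base space correspond bijectively to the solutions in non-negative
integers of
$$
d=\sum_i f_i\,\delta_{\{i\}}+\sum_{i<j}e_{ij}\,\delta_{\{i,j\}}\;.
$$
The component of a solution has Milnor number $\mu=\sum f_i+\sum e_{ij}-4$ and dimension
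$h^1(\widetilde X,\Theta_{\widetilde X})-2(r-\mu)$. Up to smooth factors its
normalisation is $Y_m$, with $m=\min e_{ij}$.
\end{claim}

\begin{proof}
Put $y=\sum z_i$ and $z=\sum a_iz_i$, with distinct constants $a_i$. This maps the
family (\ref{axes}) onto a family of plane quintics, so we have a model with $F=q$. The
curve $Z$ consists of five disjoint discs, and its ideals are
$I=(x^{f_1},\dots,x^{f_5})$, with $n=\sum f_i$. Such an ideal is admissible if and only
if all numbers
$$
e_{ij}=\ord P_{ij}+n/3-f_i-f_j
$$
are non-negative integers, and then $m(I)=\min e_{ij}$. By (\ref{cubic}) and
(\ref{order}),
$$
f_i+e_{jk}+e_{il}+e_{il'}=\tfrac12(d_{ij}+d_{ik}-d_{jk})\;.
$$
The four terms on the left belong to the four cuts which separate $i$ from $j$ and $k$.
So these equations are equivalent to the one in the Theorem.

To see that every solution arises in this way, we check that the $f_i$ determine the
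$e_{ij}$. Let $o_{ij}$ be the difference of two solutions with the same $f_i$, and
$s_i=\sum_jo_{ij}$. The equations read $o_{ij}+o_{ik}-o_{jk}=s_i$. They give
$2o_{ij}=s_i+s_j$. Summing over $j\neq i$ we find $s_i=-\sum_j s_j$ for all $i$, so
everything vanishes.

Theorem \ref{main} now gives the bijection and the normalisations. In a general
deformation with limit $I$ we may keep $F=q$. It is then a smoothing, whose singular
curves lie at the $f_i$ zeros of $\lambda_i$ and the $e_{ij}$ zeros of $p_{ij}$. This
gives $\mu$, and (\ref{prel}) gives the dimension.
\end{proof}

\head{Example}
Attach five chains of $\ell-1$ curves of self-intersection $-2$ to a $(-5)$-curve, so
that $d_{ij}=2\ell$. With $k_i=\ell-f_i$ one has $e_{ij}=k_i+k_j-\frac13\sum k$. For
$\ell=1$, the cone over the rational normal curve, only $k=0$ occurs. For $\ell=2$ there
are eleven components: $k=0$ and the permutations of $(2,1,1,1,1)$ and $(2,2,2,2,1)$.
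For $\ell=3$ the vector $k=(3,3,3,3,3)$ has all $e_{ij}=1$. The normalisation of this
component is singular, with the cone over $\PP^1\times\PP^2$ as transversal type, in
contrast to the case of quadruple points. In general we are counting lattice points in
multiples of a five-dimensional polytope, so the number of components grows like
$\ell^5$.

\neu{six}
Finally we show that Theorem \ref{cuts} has no counterpart in multiplicity six. Special
line configurations were used to construct smoothings in \cite[\S6]{JS4}. In that setting
six lines give multiplicity seven; we gain one by not using the section $w=\infty$.

Consider the graph consisting of a $(-6)$-curve met by six disjoint $(-2)$-curves. The
fundamental cycle is reduced, the multiplicity is six, and all $d_{ij}$ equal 4. The
position of the six points on the central curve is arbitrary. Put $[ij]=w_i-w_j$ and
$$
\kappa=\frac{[15][26][34]}{[16][24][35]}\;.
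$$
This is a non-constant projective invariant of six points.

\begin{claim}{Proposition}
Some singularities with this graph have a smoothing with $\mu=2$. For all those the
points on the central curve satisfy $\kappa=1$ in a suitable numbering. So the general
singularity with this graph has no such smoothing.
\end{claim}

\begin{proof}
Take a general complete quadrangle in the $(x,w)$-plane, with sides $w=w_i(x)$. It has
four triple and three double points, with distinct abscissae $x_p$. Let
$v_i=\prod(x-x_p)$, over the three of these points on the $i$th side. Homogenise $v_i$
and $w_i$ with a variable $t$. The $\varphi_{i;jk}$ and the $v_iv_j/[ij]^2$ are then
polynomials. The functions $z_i=v_i/(w-w_i)-v_i/(w_k-w_i)$, for some $k\neq i$, satisfy
equations (\ref{axes}). They generate a free $\C[x,t]$-module with basis $1$ and the
powers of the $z_i$, so we have a flat deformation of the six axes.

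For $t=0$, in the coordinate $w/x$, the poles are constant and distinct and the residues
are $x^2$. So the resolution is obtained by blowing up each of six sections twice, and
it has the required graph. For $t\neq0$ the local computation in the proof of
Proposition \ref{W} shows that the surface is smooth, with seven nodal curves. Therefore
$\mu=2$.

Conversely, a smoothing with $\mu=2$ has seven cuts. A cut with smaller side of size 3, 2
or 1 contributes 9, 8 or 5 to $\sum_{i<j}d_{ij}=60$. So four cuts have size three and
three have size two. From $\sum_jd_{ij}=20$ we see that each $i$ lies in exactly one of
the three pairs. The members of a pair have distance four, so every cut of size three
separates them. Number the ends such that the pairs are $14$, $25$, $36$ and one cut is
$123$. Up to complements the cuts of size three are then among $123$, $126$, $135$
and $234$.

At a singular curve with cut $\Xi$ we may choose $w$ such that $[ij]$ has a simple zero
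for $i,j\in\Xi$ and is a unit otherwise. In each of our cases the zeros in the numerator
and the denominator of $\kappa$ cancel. So for $t\neq0$ the function $\kappa(x,t)$ is
holomorphic on $\Delta$. At the curve with cut $123$ it has value 1. As $t\to0$ these
functions converge uniformly on the boundary, hence on $\Delta$, and the singular curves
tend to $x=0$. Therefore $\kappa(x,0)$ has value 1 at $x=0$, and this value is the
invariant of the six points on the central curve.
\end{proof}

\begin{thebibliography}{GLS}\small
\bibitem[A]{A} M. Artin, {\sl Algebraic construction of Brieskorn's resolutions}.
J. Algebra {\bf29} (1974).
\bibitem[BC]{BC} K. Behnke and J. A. Christophersen, {\sl Hypersurface sections and
obstructions (rational surface singularities)}. Compositio Math. {\bf77} (1991).
\bibitem[Ch]{Ch} J. A. Christophersen, {\sl On the components and discriminant of the
versal base space of cyclic quotient singularities}. In: Lecture Notes in Math.
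{\bf1462} (1991).
\bibitem[CG]{CG} J. A. Christophersen and T. S. Gustavsen, {\sl On infinitesimal
deformations and obstructions for rational surface singularities}. J. Algebraic Geom.
{\bf10} (2001).
\bibitem[D]{D} V. Drinfeld, {\sl On the Grinberg--Kazhdan formal arc theorem}.
arXiv:math/0203263.
\bibitem[GLS]{GLS} G.-M. Greuel, C. Lossen and E. Shustin, {\sl Introduction to
singularities and deformations}. Springer, 2007.
\bibitem[JS1]{JS1} T. de Jong and D. van Straten, {\sl Deformations of the normalization
of hypersurfaces}. Math. Ann. {\bf288} (1990).
\bibitem[JS2]{JS2} T. de Jong and D. van Straten, {\sl On the base space of a
semi-universal deformation of rational quadruple points}. Ann. of Math. {\bf134} (1991).
\bibitem[JS3]{JS3} T. de Jong and D. van Straten, {\sl On the deformation theory of
rational surface singularities with reduced fundamental cycle}. J. Algebraic Geom.
{\bf3} (1994).
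\bibitem[JS4]{JS4} T. de Jong and D. van Straten, {\sl Deformation theory of sandwiched
singularities}. Duke Math. J. {\bf95} (1998).
\bibitem[K]{K} J. Koll\'ar, {\sl Flips, flops, minimal models, etc}. Surveys in
Differential Geometry {\bf1} (1991).
\bibitem[KS]{KS} J. Koll\'ar and N. I. Shepherd-Barron, {\sl Threefolds and deformations
of surface singularities}. Invent. Math. {\bf91} (1988).
\bibitem[NP]{NP} A. N\'emethi and P. Popescu-Pampu, {\sl On the Milnor fibers of
sandwiched singularities}. arXiv:0906.2920.
\bibitem[PS1]{PS1} H. Park and D. Shin, {\sl Deformations of sandwiched surface
singularities and the minimal model program}. arXiv:2205.11165.
\bibitem[PS2]{PS2} H. Park and D. Shin, {\sl Smoothing components of normal surface
singularities and Koll\'ar's conjecture}. arXiv:2612.16025.
\bibitem[Sk]{Sk} A. N. Skorobogatov, {\sl On a theorem of Enriques--Swinnerton-Dyer}.
Ann. Fac. Sci. Toulouse Math. (6) {\bf2} (1993).
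\bibitem[SS]{SS} F. Sottile and B. Sturmfels, {\sl A sagbi basis for the quantum
Grassmannian}. J. Pure Appl. Algebra {\bf158} (2001).
\bibitem[S1]{S1} J. Stevens, {\sl On the versal deformation of cyclic quotient
singularities}. In: Lecture Notes in Math. {\bf1462} (1991).
\bibitem[S2]{S2} J. Stevens, {\sl Higher cotangent cohomology of rational surface
singularities}. arXiv preprint, April 2002.
\bibitem[St]{St} S. A. Str{\o}mme, {\sl On parametrized rational curves in Grassmann
varieties}. In: Lecture Notes in Math. {\bf1266} (1987).
\bibitem[W]{W} J. Wahl, {\sl Smoothings of normal surface singularities}. Topology
{\bf20} (1981).
\end{thebibliography}

\end{document}
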